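\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,tikz-cd,hyperref}

\newcommand{\Sph}{\mathbf{S}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}\newcommand{\E}{\mathbf{E}}\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}\newcommand{\hGm}{\widehat{\mathbf{G}}_m}
\newcommand{\T}{\mathrm{T}}\newcommand{\M}{\mathsf{M}}\newcommand{\Mb}{\overline{\mathsf{M}}}
\newcommand{\Y}{\mathsf{Y}}\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ell}{\mathrm{Ell}}\newcommand{\ori}{\mathrm{or}}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Flat}{Flat}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\Pro}{Pro}
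\DeclareMathOperator{\KU}{KU}\DeclareMathOperator{\KO}{KO}
\DeclareMathOperator{\TMF}{TMF}\DeclareMathOperator{\Tmf}{Tmf}

\numberwithin{equation}{section}
\newtheorem{theoremalph}{Theorem}\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}

\begin{document}
\title{On the Tate curve over the sphere and the moduli of oriented generalised elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Deligne--Rapoport theory of generalised elliptic curves to $\E_\infty$-rings. First, we construct the Tate curve, together with its group law, over $\Sph\ps{q}$. It is the universal deformation of the nodal cubic, and its base change to $\KU\ls{q}$ is the derived Tate curve of Davies and Linskens. Next, we prove that generalised elliptic curves form a spectral algebraic stack over the sphere, for N\'eron polygons with any number of sides. Finally, we show that the Goerss--Hopkins--Miller sheaf on the compactified moduli stack represents oriented generalised elliptic curves with irreducible fibres. This gives $\Tmf$ a modular interpretation and a universal curve.
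\end{abstract}

\tableofcontents

\section{Introduction}

Deligne and Rapoport \cite{DR} compactified the moduli stack of elliptic curves by enlarging its moduli problem to \emph{generalised elliptic curves}, whose fibres may be N\'eron polygons. The Tate curve over $\Z\ps{q}$ is such a curve, and it provides coordinates at the boundary. It defines an isomorphism
\[\Spf\Z\ps{q}\times BC_2\xrightarrow{\ \simeq\ }\Mb_\Ell^{\wedge}\]
onto the completion of the compactified stack along the cusp.

In this article we prove these statements over the sphere spectrum. We construct the Tate curve over $\Sph\ps{q}$ with its universal property (Theorem~\ref{A}) and show that generalised elliptic curves over $\E_\infty$-rings have a moduli stack (Theorem~\ref{B}). Adding orientations yields a modular description of $\Tmf$ (Theorem~\ref{C}), of the holomorphic $q$-expansion map, and of compactified moduli with level structure (Corollary~\ref{D}).

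\subsection*{Background}

Goerss, Hopkins and Miller used obstruction theory to construct a sheaf of $\E_\infty$-rings $\OO^{\mathrm{top}}$ on $\Mb_\Ell$, whose global sections are $\Tmf$; see \cite[\S12]{tmfbook}. To\"en and Vezzosi asked for a moduli problem represented by the connective form of the resulting stack \cite[Qn.4.3.3]{TV}. Away from the cusp, Lurie proved that $\OO^{\mathrm{top}}$ represents oriented elliptic curves \cite[\S7]{EC2}.

At the cusp, Davies and Linskens \cite[Th.A]{DL} lifted the smooth Tate curve to an oriented elliptic curve over $\KU\ls{q}$, unique up to homotopy subject to four conditions. They use it to recover $(\Mb_\Ell,\OO^{\mathrm{top}})$ by gluing. Their curve is assembled from $p$-complete and rational pieces, and it is defined only over $K$-theory and only where $q$ is invertible. As they point out, the glued stack does not come with a curve over it.

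\subsection*{Main results}

Our definition is the direct transcription of the classical one. A \emph{generalised elliptic curve} over an $\E_\infty$-ring is a triple $(G,X,e)$, where $G$ is a flat strict abelian group scheme acting on a flat scheme $X$ with a section $e$, and the underlying classical data is a generalised elliptic curve $X^\heartsuit$ with smooth locus $G^\heartsuit$ (Definition~\ref{def}). No further structure is imposed at the nodes.

\begin{theoremalph}\label{A}
There is a generalised elliptic curve $\T$ over $\Sph\ps{q}$ with the following properties.
\begin{enumerate}
\item Its underlying classical curve is the Tate curve over $\Z\ps{q}$.
\item Its formal group is $\hGm$.
\item Over $\Sph\ls{q}$, its $\PP$-divisible group is the Katz--Mazur group $(\Gm/q^\Z)[\PP^\infty]$.
\item Let $R$ be a connective $\E_\infty$-ring, complete along a finitely generated ideal $I\subseteq\pi_0R$. Base change of $\T$ is an equivalence from the space of maps $\Sph\ps{q}\to R$ sending $q$ into $\sqrt I$ to the space of generalised elliptic curves $(G,X,e)$ over $R$ with irreducible fibres, equipped with an equivalence $G\simeq\Gm$ over $\Spf R$.
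\item Its base change to $\KU\ls{q}$, oriented using part 2, is the curve of \cite[Th.A]{DL}.
\end{enumerate}
\end{theoremalph}

Part 4 is Tate's uniformisation theorem for $\E_\infty$-rings. In particular, $\T$ is determined by its parameter $q$ up to contractible choice.

For $n\geq1$, let $\Mb_n(R)$ be the space of generalised elliptic curves over a connective $\E_\infty$-ring $R$ whose singular geometric fibres are $n$-gons. Every generalised elliptic curve is Zariski locally of this kind. By a \emph{spectral algebraic stack} we mean an fppf sheaf which receives a map from a spectral Deligne--Mumford stack that is representable, flat, surjective, and smooth on underlying classical stacks.

\begin{theoremalph}\label{B}
For every $n\geq1$, the functor $\Mb_n$ is a spectral algebraic stack, locally almost of finite presentation over $\Sph$, extending the classical proper stack of generalised elliptic curves with $n$-gon singular fibres. It is Deligne--Mumford if $n=1$, and in general after inverting $n$. Its completion along the cusp is
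\[\bigl[\Spf\Sph\ps{q^{1/n}}/\mu_n\bigr]\times BC_2.\]
\end{theoremalph}

The Deligne--Mumford statement is sharp, since $\mu_n$ acts on the $n$-gon.

The difficulty is that $G$ is neither proper nor affine in a degenerating family. Its group law cannot be algebraised directly, and the deformation theory of $(G,X,e)$ has no evident finiteness. We algebraise instead a diagram of proper toric models of the products $G^m\times X^k$. The resulting Tate curve is then used to compute the deformation theory, by comparing a calculation at the node with Serre--Tate theory away from it.

\subsection*{Applications}

An \emph{oriented} generalised elliptic curve over a possibly nonconnective $\E_\infty$-ring $R$ is a generalised elliptic curve over $\tau_{\geq0}R$ with an orientation of the formal group $\widehat G$ over $R$, in the sense of \cite[\S4.3]{EC2}.

\begin{theoremalph}\label{C}
Oriented generalised elliptic curves with irreducible fibres are represented by a nonconnective spectral Deligne--Mumford stack $\Mb_1^\ori$, and
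\[\Mb_1^\ori\simeq(\Mb_\Ell,\OO^{\mathrm{top}}).\]
In particular, $(\Mb_\Ell,\OO^{\mathrm{top}})$ carries a universal oriented generalised elliptic curve, and $\Tmf=\Gamma(\Mb_1^\ori,\OO)$.
\end{theoremalph}

This answers the periodic form of the question of To\"en and Vezzosi. Goerss--Hopkins obstruction theory enters only in the comparison with $\OO^{\mathrm{top}}$.

\begin{coralph}\label{D}
\begin{enumerate}
\item Evaluation on $\T$ defines a map of $\E_\infty$-rings $\Tmf\to\KO\ps{q}$ lifting the holomorphic $q$-expansion.
\item Over $\Sph[1/N]$, oriented generalised elliptic curves with a $\Gamma(N)$- or $\Gamma_1(N)$-structure are represented by a nonconnective spectral Deligne--Mumford stack. Its underlying stack is the classical compactified modular curve, and its structure sheaf consists of elliptic cohomology theories on affines.
\end{enumerate}
\end{coralph}

\subsection*{Outline}

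Section~\ref{s2} contains the definition and its formal properties. In Section~\ref{s3} we classify curves all of whose fibres are singular. In Section~\ref{s4} we construct the Tate curve and prove parts 1--3 of Theorem~\ref{A}. In Section~\ref{s5} we prove Theorem~\ref{B} and part 4 of Theorem~\ref{A}. Section~\ref{s6} treats orientations and proves the remaining statements.

\subsection*{Previous and future work}

The idea of building a spectral Tate curve from toric varieties is Lurie's \cite[\S4.3]{survey}. Smits has developed spectral toric geometry and constructed the Tate curve as a scheme over $\Sph\ps{q}$, as announced in \cite{DL} and reported in \cite{EH}. We know that work only through these descriptions, and we claim no novelty for the underlying scheme of $\T$. Our contribution is the universal property, the moduli stacks, and the identification of $\OO^{\mathrm{top}}$ as a moduli space at the cusp.

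Polyhedral models of degenerating abelian varieties go back to Mumford \cite{Mum} and Faltings--Chai \cite{FC}. Considering all models at once is familiar from logarithmic abelian varieties \cite{KKN}. Passing through the Katz--Mazur group \cite[\S8.7]{KM} and the Serre--Tate theorem is the strategy of \cite{DL}, which we use here to compute tangent spaces. Our treatment of representability and orientations follows the pattern of \cite{EC1,EC2}.

We leave two matters open. We do not compare the stacks of Corollary~\ref{D}(2) with the logarithmic construction of Hill and Lawson \cite{HL}. Also, the universal group $G$ over $\Mb_1^\ori$ is the kind of input from which \cite{GM,LMN} produce equivariant cohomology theories, and we do not study the resulting equivariant form of $\Tmf$.

\subsection*{Notation}

Categories are $\infty$-categories unless called ordinary, and \emph{rings} are connective $\E_\infty$-rings unless stated otherwise. We write $\Sph[Q]=\Sigma^\infty_+Q$ for a commutative monoid $Q$. Polynomial rings are of this form, as are the rings of functions on $\Gm$ and $\mu_n$. The underlying classical object of $Y$ is $Y^\heartsuit$, mapping spectra are denoted by $\map$, and $L$ denotes $\E_\infty$-cotangent complexes. A \emph{commutative group} is a grouplike $\E_\infty$-monoid. An \emph{abelian group} is a strict one, that is, a product-preserving functor on lattices \cite[\S1.2]{EC1}. For an adic ring $R$, the functor $\Spf R$ consists of the $R$-algebras in which the ideal of definition is nilpotent.

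We write $\M$ for the moduli functor of strict elliptic curves. It is a spectral Deligne--Mumford stack, locally almost of finite presentation over $\Sph$ \cite[Th.2.4.1]{EC1}.

\section{Generalised elliptic curves over \texorpdfstring{$\E_\infty$}{E-infinity}-rings}\label{s2}

Let $\Flat(R)$ be the category of spectral schemes $Y$, flat over $R$, such that $Y^\heartsuit$ is separated and finitely presented over $\pi_0R$. Such a $Y$ is almost of finite presentation over $R$. Base change to the quotient of $\pi_0R$ by a nilpotent ideal detects equivalences in $\Flat(R)$, and it does not change the category of \'etale $Y$-schemes.

\begin{mydef}\label{def}
A \emph{generalised elliptic curve} over $R$ is a triple $(G,X,e)$ consisting of an abelian group $G$ in $\Flat(R)$, an object $X$ of $\Flat(R)$ with a $G$-action, and a point $e\in X(R)$. We require that the orbit map of $e$ identifies $G^\heartsuit$ with the smooth locus of $X^\heartsuit$, and that this makes $X^\heartsuit$ a generalised elliptic curve in the sense of \cite[II.1.12]{DR}.
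\end{mydef}

If $X^\heartsuit$ is smooth, then $G\simeq X$, so $\M$ is an open subfunctor of $\Mb_n$. We call a curve \emph{degenerate} if all its geometric fibres are singular. The degenerate curves form the completion $\Mb_n^\wedge\subseteq\Mb_n$ along the cusp. We fix $n$ from now on, and use the following classical facts.

\begin{itemize}
\item[(C1)] On discrete rings, $\Mb_n$ is an algebraic stack with finite diagonal, proper and smooth over $\Z$. It is Deligne--Mumford if $n=1$ or if $n$ is inverted \cite[\S3.1]{Ces}.
\item[(C2)] Modulo a nilpotent ideal, a degenerate curve over a discrete ring is fppf locally the standard $n$-gon \cite[II.1.15]{DR}. The latter has smooth locus $\Gm\times\Z/n$ and automorphism group $\mu_n\times C_2$, acting by $(z,i)\mapsto(\zeta^iz,i)$ and by inversion \cite[II.1.10]{DR}, \cite[\S2.1]{Ces}.
\end{itemize}

\begin{lemma}\label{cohesive}
The functor $\Mb_n$ is nilcomplete: $\Mb_n(R)\simeq\lim_d\Mb_n(\tau_{\leq d}R)$. If $A\to B$ is any map of rings and $B'\to B$ is surjective on $\pi_0$ with nilpotent kernel, then
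\[\Mb_n(A\times_BB')\simeq\Mb_n(A)\times_{\Mb_n(B)}\Mb_n(B').\]
\end{lemma}

\begin{proof}
Both statements hold for categories of flat modules \cite[\S16.2, \S19.2]{SAG}, hence for flat algebras. They follow for $\Flat(-)$: to glue $Y_A$ and $Y_{B'}$, equip the topological space of $Y_A$ with the fibre product of the structure sheaves, and argue similarly for nilcompleteness. Forming triples $(G,X,e)$ commutes with limits of categories with finite products. The conditions of Definition~\ref{def} amount to properness of $X^\heartsuit$ and conditions on geometric fibres, so they are insensitive to nilpotent thickenings.
\end{proof}

Let $\eta\in\Mb_n(A)$. By Lemma~\ref{cohesive}, there is an exact functor $\Theta_\eta$ from bounded below $A$-modules to spectra such that, for connective $M$, the space $\Omega^\infty\Theta_\eta(M)$ is the fibre of $\Mb_n(A\oplus M)\to\Mb_n(A)$ over $\eta$. It has three immediate properties.
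\begin{itemize}
\item[($\Theta1$)] For $A\to B$ and a $B$-module $M$, we have $\Theta_\eta(M)\simeq\Theta_{\eta_B}(M)$, because $A\oplus M=A\times_B(B\oplus M)$.
\item[($\Theta2$)] $\Theta_\eta(M)\simeq\lim_d\Theta_\eta(\tau_{\leq d}M)$.
\item[($\Theta3$)] If $M$ is discrete, then $\Theta_\eta(M)$ is $1$-truncated, by ($\Theta1$) and (C1).
\end{itemize}

\begin{lemma}\label{formal}
\begin{enumerate}
\item $\Theta_\eta$ preserves filtered colimits of discrete modules.
\item If $A^\bullet$ is the \v Cech nerve of a faithfully flat map $A\to A^0$, then $\Theta_\eta(M)\simeq\Tot\Theta_\eta(M\otimes_AA^\bullet)$.
\item $\Mb_n$ is an fppf sheaf.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 1 we may take $A$ discrete, and we must show that $M\mapsto\Mb_n(A\oplus\Sigma^iM)$ preserves filtered colimits for each $i\geq0$. Lifts of $Y\in\Flat(A)$ to $A\oplus\Sigma^iM$ form the space $\Map(L_{Y/A},\Sigma^{i+1}\OO_Y\otimes M)$. Lifts of a map $f\colon Y\to Y'$ are nullhomotopies of a point of $\Map(f^*L_{Y'/A},\Sigma^{i+1}\OO_Y\otimes M)$; see \cite[\S19.4]{SAG}. These cotangent complexes are almost perfect, so $M\mapsto\Flat(A\oplus\Sigma^iM)$ preserves filtered colimits.

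These categories have $i$-truncated mapping spaces. In such a category, a monoid or an action is determined by a bounded truncation of its bar construction, and a commutative monoid is a monoid iterated a bounded number of times \cite[\S4.1.6, \S5.1]{HA}. So these structures commute with our colimits. Refining a commutative group $G$ to an abelian group means giving a map of $\E_1$-rings $\Z\to\mathrm{End}(G)$. The target is $i$-truncated. The source has an $\E_1$-cell structure with finitely many cells in each dimension, since the homotopy groups of $\Sph$ are finitely generated. Hence this structure commutes with our colimits too.

For part 2, exactness and ($\Theta2$) reduce us to discrete $M$. The cofibre of $M\to\Tot_j(M\otimes_AA^\bullet)$ is then concentrated in degree $-j$, so $\Theta_\eta$ takes it to a $(1-j)$-truncated spectrum. As $\Theta_\eta$ commutes with the finite limit $\Tot_j$, the claim follows on letting $j\to\infty$.

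Part 3 holds on discrete rings by (C1). The Postnikov tower of a ring consists of square-zero extensions and commutes with flat base change. The general case therefore follows by induction from part 2 and Lemma~\ref{cohesive}.
\end{proof}

\section{Degenerate curves}\label{s3}

We now show that a degenerate curve is determined by a single parameter $t$, which appears in the equation $xy=t$ of a node. We first show that the group $G$ has no moduli.

\begin{lemma}\label{torus}
Let $G$ be an abelian group in $\Flat(R)$ such that $G^\heartsuit$ is a split torus. Then $\Hom(G,\Gm)\to\Hom(G^\heartsuit,\Gm^\heartsuit)$ is an equivalence.
\end{lemma}

\begin{proof}
We work with presheaves on the affine objects of $\Flat(R)$. The abelian group $\Gm$ is coinduced from the commutative group $\mathrm{GL}_1$, so $\Hom(G,\Gm)$ is the space of maps of presheaves of spectra $G\to\mathrm{gl}_1$. The Postnikov tower of $\mathrm{gl}_1$ has bottom term $A\mapsto(\pi_0A)^\times$, and maps from $G$ to this term are the characters of $G^\heartsuit$. The other layers are shifts of presheaves $\underline M\colon A\mapsto A\otimes_RM$ with $M$ discrete. It therefore suffices to show that $\map(G,\underline M)=0$.

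Since $G=\operatorname{colim}_k\Sigma^{-k}\Sigma^\infty B^kG$, it is enough that the reduced cohomology of $B^kG$ with coefficients in $\underline M$ vanishes for $k\geq1$. For $k=1$ this is the higher cohomology of the torus $G^\heartsuit$ with coefficients in $M$, which is zero. The general case follows by induction, for all split tori at once, from $B^{k+1}G=|B^k(G^\bullet)|$.
\end{proof}

Affine schemes with a $\Gm$-action correspond to $\Z$-graded rings \cite[Th.4.1]{Mou}. Give $x$ weight $1$ and $y$ weight $-1$.

\begin{lemma}\label{node}
Consider graded $R$-algebras $B$ with graded maps $\iota_0\colon B\to R[x^{\pm1}]$ and $\iota_1\colon B\to R[y^{\pm1}]$, such that $\iota_0$ is an equivalence in weights $\geq0$ and $\iota_1$ is an equivalence in weights $\leq0$. The space of these triples is equivalent to $\Map(\Sph[t],R)$. A map $\Sph[t]\to R$ corresponds to $B=\Sph[x,y]\otimes_{\Sph[t]}R$, where $t=xy$.
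\end{lemma}

\begin{proof}
The map $\iota_0$ restricts to an equivalence of graded algebras $B_{\geq0}\simeq R[x]$. Conversely, such an equivalence induces $B[x^{-1}]\simeq R[x^{\pm1}]$ and so recovers $\iota_0$. The same holds for $\iota_1$. Our data is thus a graded $R[x,y]$-algebra $B$ for which $R[x]\to B_{\geq0}$ and $R[y]\to B_{\leq0}$ are equivalences.

The weight zero part of $R[x,y]$ is $R[t]$. Hence the functor $C\mapsto R[x,y]\otimes_{R[t]}C$, from $R[t]$-algebras to graded $R[x,y]$-algebras, is fully faithful with right adjoint $B\mapsto B_0$. As $R[x,y]$ is free over $R[t]$ on $1$ and the positive powers of $x$ and of $y$, its image consists of those $B$ for which all the maps $x^i\colon B_0\to B_i$ and $y^i\colon B_0\to B_{-i}$ are equivalences. Our data is therefore an $R[t]$-algebra $C$ such that $R\to C$ is an equivalence. This is the same as an $R$-algebra map $R[t]\to R$.
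\end{proof}

\begin{mydef}
A \emph{framing} of a degenerate curve in $\Mb_n(R)$ is an equivalence of abelian groups $G\simeq\Gm\times\Z/n$ such that $\lim_{z\to0}(z,0)\cdot e=\lim_{z\to\infty}(z,1)\cdot e$ in each geometric fibre.
\end{mydef}

\begin{prop}\label{local}
The framings of a degenerate curve form a $\mu_n\times C_2$-torsor. The functor of framed degenerate curves is $\Spf\Sph\ps{t}$.
\end{prop}

\begin{proof}
Let $G^\circ$ be the identity component. By (C2) and the rigidity of tori \cite[X.2.3]{SGA3}, $(G^\circ)^\heartsuit$ is a one-dimensional torus. So by Lemma~\ref{torus}, the equivalences $G^\circ\simeq\Gm$ form a $C_2$-torsor. Given one of them, the condition on limits singles out a component $G^1$ of $G$. Extending it to a framing means choosing a point in the fibre of $n\colon G^1\to G^\circ$ over the identity, and this fibre is a $\mu_n$-torsor. This proves the first claim.

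Now let $(G,X,e)$ be framed. By (C2), its reduction modulo a nilpotent ideal is uniquely isomorphic to the framed standard $n$-gon. The node of the latter between the components $0$ and $1$ has the $\Gm$-equivariant \'etale neighbourhood $\{xy=0\}$. This lifts uniquely to an affine \'etale $X$-scheme $W$ with a $\Gm$-action. The complement of the node in $W$ is $\Gm\sqcup\Gm$, the two copies being identified with the components $0$ and $1$ of $G$. We obtain a $G$-equivariant elementary Nisnevich square
\begin{equation}\label{pushout}
\begin{tikzcd}
\Z/n\times(\Gm\sqcup\Gm)\ar[r]\ar[d]&\Z/n\times W\ar[d]\\
\Gm\times\Z/n\ar[r]&X,
\end{tikzcd}
\end{equation}
which is a pushout of \'etale sheaves. Its left vertical map does not depend on $X$. The ring of functions on $W$ and its restrictions to the two copies of $\Gm$ satisfy the hypotheses of Lemma~\ref{node}, because they do so modulo a nilpotent ideal and everything is flat. We get a map $\Sph[t]\to R$, and $t$ is nilpotent in $\pi_0R$.

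Conversely, take such a map and put $W=\Spec(\Sph[x,y]\otimes_{\Sph[t]}R)$. As $t$ is nilpotent, $\Gm\sqcup\Gm\to W$ is an open immersion. The pushout (\ref{pushout}) is then an algebraic space with a $\Gm\times\Z/n$-action. It is a flat nilpotent thickening of the standard $n$-gon, hence a scheme and a framed curve. The two constructions are inverse, since (\ref{pushout}) is a pushout and \'etale lifts are unique.
\end{proof}

\section{The Tate curve over the sphere}\label{s4}

We now algebraise the universal framed curve. Put $q=t^n$ and
\[\Y=[\Spec\Sph\ps{t}/\mu_n].\]
The open substack of $\Y$ where $t$ is invertible is $\Spec\Sph\ls{q}$.

\begin{lemma}\label{gaga}
Let $R$ be a noetherian ring, complete along $t\in\pi_0R$. Completion is fully faithful on the proper objects of $\Flat(R)$. A proper flat formal scheme over $\Spf R$ lies in its image if the underlying classical formal scheme is the completion of a proper $\pi_0R$-scheme.
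\end{lemma}

\begin{proof}
For discrete $R$ this is \cite[\S5.4]{EGA}. Lifting objects and morphisms from $\tau_{\leq d}R$ to $\tau_{\leq d+1}R$ is governed by the spectra $\map(f^*L_{Y'/\pi_0R},\OO_Y\otimes\pi_{d+1}R)$, for maps $f\colon Y\to Y'$ of proper flat $\pi_0R$-schemes. Both arguments are almost perfect, so these spectra are unchanged by completion \cite[Th.8.5.0.3]{SAG}. Now use nilcompleteness.
\end{proof}

\subsection{Toric models}

We first record the operations that $G$ and $X$ must carry. Let $\mathcal L$ be the ordinary category whose objects are pairs $a=(m,k)$ of natural numbers. We think of $a$ as $\R^{m+k}$, with coordinates $g_1,\dots,g_m,h_1,\dots,h_k$. A morphism is a linear map such that
\begin{itemize}
\item each $g$-component is an integral combination of the $g_j$, and
\item each $h$-component is such a combination, or such a combination plus a single $h_s$.
\end{itemize}
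The category $\mathcal L$ has finite products. In it, $(1,0)$ is an abelian group acting on the pointed object $(0,1)$. So a product-preserving functor $\mathcal L\to\Flat(R)$ gives a triple $(G,X,e)$. Morphisms of $\mathcal L$ respect the subsets $Z_a=\Z^m\times\R^k$.

For a rational polytope $\sigma\subset\R^r$, let $Q_\sigma$ be the monoid of functions $\ell+c$ that are nonnegative on $\sigma$, where $\ell$ is an integral linear form and $c\in\Z$. We write $t$ for the constant function $1$. The monoid $Q_\sigma$ is finitely generated, and $\Sph[Q_\sigma]$ is a free $\Sph[t]$-module. Inverting $t$ gives the torus $\Gm^r$ over $\Sph[t^{\pm1}]$, and faces of $\sigma$ give open immersions.

\begin{construction}\label{models}
We define an ordinary category $\mathcal D$ with two kinds of objects $d$. Each has a rank $r$, and to each we attach an $\Sph[t]$-scheme $\widetilde P_d$.

\emph{Models} are pairs $d=(a,\Phi)$, where $a=(m,k)$, $r=m+k$, and $\Phi$ is a finite set of morphisms $a\to(0,1)$ of $\mathcal L$ containing the set $\Phi_0$ of coordinate functions. The hyperplanes $\phi=i$, for nonzero $\phi\in\Phi$ and $i\in\Z$, cut $\R^r$ into rational polytopes, which we call cells. For $\Phi_0$ these are the unit cubes and their faces. By the shape of the forms $\phi$, no cube contained in $Z_a$ is subdivided. We glue $\widetilde P_d$ from the charts $\Spec\Sph[Q_\sigma]$ as $\sigma$ runs over the cells.

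\emph{Torsion objects} are pairs $d=[r,N]$ with $N\geq1$. For $v\in\frac nN\Z^r$, let $Q_{v,N}$ be the quotient of $Q_{\{v\}}$ by the group of units $N\ell-N\ell(v)$. Then $\Sph[Q_{v,N}]$ is free of rank $N^r$ over $\Sph[t]$. We put $\widetilde P_d=\coprod_v\Spec\Sph[Q_{v,N}]$.

A morphism $(a,\Phi)\to(a',\Phi')$ is a morphism $\alpha\colon a\to a'$ of $\mathcal L$ with $\Phi'\circ\alpha\subseteq\Phi$. Such an $\alpha$ maps each cell into a cell. A morphism from $[r,N]$ to a model, or to $[r',N']$ with $N\mid N'$, is any integral linear map. There are no other morphisms.

Pullback of functions makes $\widetilde P_d$, with the translation action of $n\Z^r$, a functor of $d$. All of this takes place in the ordinary category of commutative monoids before $\Sph[-]$ is applied, so no coherence needs to be checked. The action is free and properly discontinuous on the $t$-completion, because it is so on cells. We define
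\[\mathfrak P_d=\widetilde P_d^{\,\wedge}/n\Z^r.\]

The functor $d\mapsto\mathfrak P_d$ has two commuting symmetries. The class of $c$ modulo $n$ is preserved by linear maps and by translations in $n\Z^r$, and it vanishes on the relations defining $Q_{v,N}$. This grading gives an action of $\mu_n$ covering $t\mapsto\zeta t$. The map $v\mapsto-v$ gives an action of $C_2$ over the base.
\end{construction}

Let $\mathfrak X$ be the value of $\mathfrak P$ on $((0,1),\Phi_0)$. Its reduction modulo $t$ is the $n$-gon. For any $a$, the value on $(a,\Phi_0)$ is $\mathfrak X^r$.

\begin{lemma}\label{algebraise}
The functor $d\mapsto\mathfrak P_d$ is the completion of a functor $d\mapsto P_d$ to proper objects of $\Flat(\Sph\ps{t})$. This functor is equivariant for $\mu_n\times C_2$.
\end{lemma}

\begin{proof}
Each $\mathfrak P_d$ is flat, and for torsion objects it is finite. The classical formal curve $\mathfrak X^\heartsuit$ is projective, since a section through each component gives an ample divisor. For a model $d=(a,\Phi)$, the map $\mathfrak P_d\to\mathfrak X^r$ is \'etale locally the map of toric varieties given by a subdivision, so $\mathfrak P_d$ is proper. The map $\mathfrak P_d\to\mathfrak X^\Phi$ is affine, because the preimage in $\R^r$ of a cube of $\R^\Phi$ is empty or a single cell. It is therefore finite, and $\mathfrak P_d^\heartsuit$ is projective. Now apply Lemma~\ref{gaga} over $\Sph\ps{t}$ and, for the equivariance, over the rings of functions on $\mu_n^j\times\Spec\Sph\ps{t}$.
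\end{proof}

For a model $d=(a,\Phi)$, the special fibre of $P_d$ is stratified by the cells modulo $n\Z^r$. Let $U_d\subseteq P_d$ be the complement of the closed union of those strata whose cells are not contained in $Z_a$. For a torsion object, let $U_d=P_d[t^{-1}]$. Then $U$ is an open subfunctor of $P$. Write $X$ for its value on $((0,1),\Phi_0)$ and $G$ for its value on $((1,0),\Phi_0)$. Thus $X$ algebraises $\mathfrak X$, and $G$ is the complement of the nodes in $X$. Moreover,
\begin{equation}\label{products}
U_{((m,k),\Phi_0)}=G^m\times X^k.
\end{equation}

\begin{lemma}\label{independent}
The map $U_{(a,\Phi)}\to U_{(a,\Phi_0)}$ is an equivalence.
\end{lemma}

\begin{proof}
The source is the preimage of the target under $\pi\colon P_{(a,\Phi)}\to P_{(a,\Phi_0)}$. By flatness we may pass to classical schemes. A closed point $w$ of $P_{(a,\Phi_0)}$ lies over $t=0$, so its complete local ring $\widehat\OO_w$ is also a complete local ring of $\widetilde P_{(a,\Phi_0)}$. The base changes to $\widehat\OO_w$ of $\pi$ and of the toric map $\widetilde\pi\colon\widetilde P_{(a,\Phi)}\to\widetilde P_{(a,\Phi_0)}$ are proper and have the same formal completion. Hence they are isomorphic.

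Now $\widetilde\pi$ is an isomorphism where $t$ is invertible, and also over the charts of the cubes in $Z_a$, since these are not subdivided. So $\pi$ becomes an isomorphism over the preimage of $U_{(a,\Phi_0)}$ in $\Spec\widehat\OO_w$. The maps $\Spec\widehat\OO_w\to P_{(a,\Phi_0)}$ are flat and jointly surjective, which proves the claim.
\end{proof}

\subsection{The group law}

For fixed $a$, the models $(a,\Phi)$ form a cofiltered system. Given $\alpha\colon a\to a'$ and $\Phi'$, the set $\Phi=\Phi_0\cup\Phi'\circ\alpha$ makes $\alpha$ a morphism of $\mathcal D$. We thus get a functor of ordinary categories
\[\mathcal L\to\Pro(\mathcal D),\qquad a\mapsto\{(a,\Phi)\}_\Phi.\]
Apply $\Pro(U)$. By Lemma~\ref{independent} the resulting pro-objects are constant, so we obtain a functor $\mathcal L\to\Flat(\Sph\ps{t})$. It preserves products by (\ref{products}). We write $\T_n=(G,X,e)$ for the associated triple, and $\T=\T_1$.

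For $q\in\Gm(A)$, let $\Gm/q^\Z$ be the cofibre of $q\colon\Z\to\Gm$ in sheaves of $\Z$-modules. Its torsion $(\Gm/q^\Z)[\PP^\infty]$ is an extension of $\Q/\Z$ by $\mu_{\PP^\infty}$.

\begin{theorem}\label{tate}
The triple $\T_n$ is a generalised elliptic curve over $\Sph\ps{t}$, and it descends to a map $\Y\times BC_2\to\Mb_n$. Moreover:
\begin{enumerate}
\item Its $t$-completion is the framed curve with parameter $t$ of Proposition~\ref{local}, and $\T_n^\heartsuit$ is the classical $n$-gon Tate curve.
\item Its formal group is $\hGm$, on which $C_2$ acts by inversion.
\item Over $\Spec\Sph\ls{q}\subset\Y$, its $\PP$-divisible group is $(\Gm/q^\Z)[\PP^\infty]$.
\end{enumerate}
\end{theorem}

\begin{proof}
The $t$-completion of $U_{(a,\Phi)}$ is built from the cubes in $Z_a$ alone. For $i\in\Z$, the monoid $Q_{\{i\}}$ is $\Z\cdot(v-i)\oplus\mathbf N\cdot t$, and the analogous description in higher rank is natural in linear maps. So the completion $\mathfrak G$ of $G$ is $\Gm\times\Z/n$ as an abelian group. The monoid $Q_{[0,1]}$ is free on $x=v$ and $y=1-v$, whose product is $t$. Hence $\mathfrak X$ is the pushout (\ref{pushout}) with parameter $t$.

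It follows that the proper flat curve $X^\heartsuit$ is smooth away from the nodes of its special fibre, and that $\T_n$ is a generalised elliptic curve. The curve $\T_n^\heartsuit$ has the same formal completion as the Tate curve of \cite[VII.1]{DR}. The two are therefore isomorphic, since the diagonal in (C1) is finite. The descent statement follows from Lemma~\ref{algebraise} and Lemma~\ref{formal}(3).

For part 2, the ring of functions on the formal completion of $G^r$ along the identity is, as a module, a product of copies of $\Sph\ps{t}$. It is thus $t$-complete, so it agrees with the ring of functions on the completion of $\mathfrak G^r$ along the identity. This identifies $\widehat G^r$ with $\hGm^r$, naturally in the lattice $\Z^r$.

For part 3, put $K_N=U_{[1,N]}$ and $E=G[t^{-1}]$. If $v=nb/N$, then $\Spec\Sph[Q_{v,N}][t^{-1}]$ is the fibre of $N\colon\Gm\to\Gm$ over $q^b$. So $\widetilde P_{[1,N]}[t^{-1}]$ is the fibre of the homomorphism
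\[\Gm\times\Z\to\Gm,\qquad(z,b)\mapsto z^Nq^{-b}.\]
The period $n$ acts by translation by $(q,N)$. Hence $K_N=(\Gm/q^\Z)[N]$, and likewise $U_{[r,N]}=K_N^r$. These identifications come from isomorphisms of character groups, so they are natural in $r$ and $N$ and are $\mu_n$-equivariant.

The identity matrices give maps $[r,N]\to\{((r,0),\Phi)\}_\Phi$ in $\Pro(\mathcal D)$. These induce homomorphisms of abelian groups $K_N\to E$, compatible in $N$, and so a map $(\Gm/q^\Z)[\PP^\infty]\to E[\PP^\infty]$. It remains to see that $K_N\to E[N]$ is an equivalence. Both sides are finite flat of rank $N^2$, so it suffices to show that the classical kernel is trivial. Consider the map $P_{[1,N]}\to X$, whose source is finite over $\Sph\ps{t}$. A component with $v\notin n\Z$ misses the section $e$ modulo $t$, so it misses $e$ altogether. The component with $v=0$ is $\mu_N\subset\mathfrak G$, which meets $e$ only in the identity.
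\end{proof}

Taking $n=1$ proves parts 1--3 of Theorem~\ref{A}.

\begin{cor}\label{completion}
The curve $\T_n$ induces an equivalence $[\Spf\Sph\ps{t}/\mu_n]\times BC_2\simeq\Mb_n^\wedge$.
\end{cor}

\begin{proof}
By Proposition~\ref{local} and Theorem~\ref{tate}(1), the map $\Spf\Sph\ps{t}\to\Mb_n^\wedge$ is the torsor of framings. We must check that the action of $\mu_n\times C_2$ from Construction~\ref{models} is simply transitive on its fibres. The fibres are finite flat, so this can be checked classically. The coordinate $v-i$ on the $i$th component has weight $-i$ for $\mu_n$, and $C_2$ acts by inversion. The claim now follows from (C2).
\end{proof}

\section{The moduli stack of generalised elliptic curves}\label{s5}

Our next aim is to show that $\Mb_n$ has a cotangent complex. The main case is that of the Tate curve. It requires a spectral form of the classical Serre--Tate coordinate.

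\begin{lemma}\label{stcoordinate}
Let $k$ be a field of characteristic $p$, let $M$ be a connective $k$-module, and put $A=k\oplus M$. For $q_0\in k^\times$, the construction $q\mapsto(\Gm/q^\Z)[p^\infty]$ is an equivalence from the space of lifts of $q_0$ to $\Gm(A)$ to the space of deformations of $(\Gm/q_0^\Z)[p^\infty]$ to $A$.
\end{lemma}

\begin{proof}
The \'etale group $\Q_p/\Z_p$ has a contractible space of deformations, and so does its Cartier dual $\mu_{p^\infty}$. The map onto the \'etale quotient lifts uniquely to any deformation. So deformations of our group are deformations of the extension of $\Q_p/\Z_p$ by $\mu_{p^\infty}$; see \cite[\S2.4, \S2.5]{EC2}.

The cofibre of $\mu_{p^\infty}\to\Gm$ is a sheaf of $\Z[1/p]$-modules. Hence the space of such extensions over $A$ is $\Map_\Z(\Q_p/\Z_p,B\Gm(A))$, where $B\Gm(A)$ is the connective $\Z$-module of $\Gm$-torsors. Up to sign, our construction sends $q\in\Map_\Z(\Sigma\Z,B\Gm(A))$ to its composite with the boundary map $\Q_p/\Z_p\to\Sigma\Z$.

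Write $B\Gm(A)=B\Gm(k)\oplus V$. The fibre of the boundary map is $\Z[1/p]$, so it suffices to show that $\map_\Z(\Z[1/p],V)=0$. Viewing torsors as graded algebras gives $V=\tau_{\geq0}\map_\Sph(\Z,\Sigma M)$. The homotopy groups of $V$ are therefore killed by $p$, and the claim follows.
\end{proof}

Put $B=\Z\ps{t}$ and $\eta=\T_n^\heartsuit\in\Mb_n(B)$. Let $L$ and $L'$ be the pullbacks to $B$ of the cotangent complexes over $\Sph$ of $[\Spec\Sph[t]/\mu_n]$ and of $\Y$, respectively. The module $L$ is almost perfect, hence $t$-complete. The cofibre of $L\to L'$ is $L_{\Sph\ps{t}/\Sph[t]}\otimes B$, on which $t$ is invertible. So $L\to L'$ has a unique retraction $\rho$. Combining $\rho$ with the derivative of $\Y\to\Mb_n$ gives
\[\kappa\colon\map_B(L,M)\xrightarrow{\rho^*}\map_B(L',M)\longrightarrow\Theta_\eta(M).\]

\begin{prop}\label{ks}
The map $\kappa$ is an equivalence for every bounded below $B$-module $M$.
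\end{prop}

\begin{proof}
By exactness and ($\Theta2$), we may assume that $M$ is discrete. The fibre of $M\to M[t^{-1}]$ has $t$-power torsion homotopy groups. So we may assume that $M$ is either $t$-power torsion or a $B[t^{-1}]$-module.

Suppose first that $t^jM=0$. Then $\rho^*$ is an equivalence, and the second map is an equivalence by ($\Theta1$) and Corollary~\ref{completion}. A general $t$-power torsion module is a filtered colimit of such modules. Both sides of $\kappa$ preserve this colimit, by almost perfectness of $L$ and Lemma~\ref{formal}(1).

On $B[t^{-1}]$-modules, ($\Theta1$) shows that $\Theta_\eta$ is corepresented by the pullback $L''$ of the cotangent complex of $\M$. Thus $\kappa$ is induced by a map of almost perfect modules $L''\to L[t^{-1}]$, whose target is the pullback of $L_{\Sph[q^{\pm1}]}$. It suffices to show that this map is an equivalence over each residue field $k$ of $B[t^{-1}]$.

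Let $k$ have characteristic $p$. Lurie's Serre--Tate theorem \cite[Th.7.0.1]{EC1} says that deformations of a strict elliptic curve over $k$ to $k\oplus M$ are equivalent to deformations of its $p$-divisible group. By Theorem~\ref{tate}(3), and because $\rho$ is a retraction, the composite of $\kappa$ with this equivalence is the derivative of $q\mapsto(\Gm/q^\Z)[p^\infty]$. This is an equivalence by Lemma~\ref{stcoordinate}.

Let $k$ have characteristic zero. By the Serre--Tate theorem, the complete local rings of $\M$ at closed points are spectral deformation rings of $p$-divisible groups. These become discrete after inverting $p$ \cite[\S6.3]{EC2}, so $\M$ is rationally a classical stack. Hence $L''\otimes k$ and $L\otimes k=k\,dq$ are both one-dimensional and concentrated in degree zero. The map between them sends $dj$ to $j'(q)\,dq$, where $j(q)=q^{-1}+744+\cdots$ is the $j$-invariant of the Tate curve. The series $j'(q)=-q^{-2}+\cdots$ is a unit of $\Z\ls{q}$, so the map is an isomorphism.
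\end{proof}

\begin{theorem}\label{cotangent}
The functor $\Mb_n$ has an almost perfect cotangent complex over $\Sph$.
\end{theorem}

\begin{proof}
By ($\Theta1$), it suffices to show that $\Theta_\eta$ is corepresented by an almost perfect module for every ring $A$ and every $\eta\in\Mb_n(A)$.

This property is local for the flat topology. Indeed, suppose that it holds over a faithfully flat $A$-algebra $A^0$. Then it holds compatibly over the \v Cech nerve $A^\bullet$, and the corepresenting modules descend to an almost perfect $A$-module $L_\eta$. By Lemma~\ref{formal}(2), the universal classes descend to a point of $\Omega^\infty\Theta_\eta(L_\eta)$. The resulting map $\map(L_\eta,-)\to\Theta_\eta$ is an equivalence on $A^0$-modules, hence on all modules by the same lemma.

Suppose that $A$ is discrete. By (C1) and ($\Theta1$), we may assume that $A$ is noetherian. Let $I=(f_1,\dots,f_s)$ cut out the locus of singular fibres. The torsor of framings over $\Spf A^\wedge_I$ is $\Spf A'$ for a finite faithfully flat $A^\wedge_I$-algebra $A'$. Then
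\begin{equation}\label{cover}
A\to A'\times\textstyle\prod_iA[f_i^{-1}]
\end{equation}
is faithfully flat. Over $A[f_i^{-1}]$ the curve is smooth, and we use the cotangent complex of $\M$. Over $A'$, Proposition~\ref{local} gives a map $\Z\ps{t}\to A'$ and an isomorphism between the formal completions of $\eta$ and of the pullback of $\T_n^\heartsuit$. This isomorphism algebraises because the diagonal in (C1) is finite. So Proposition~\ref{ks} applies over $A'$.

For general $A$, consider the functor $M\mapsto\Omega^{\infty+1}\Theta_\eta(M)$ on connective modules. By the discrete case, $\Theta_\eta$ preserves products of discrete modules. Exactness and ($\Theta2$) then show that our functor preserves all products. It preserves pullbacks by exactness and ($\Theta3$). It preserves $\aleph_1$-filtered colimits by Lemma~\ref{formal}(1) and ($\Theta2$). By the adjoint functor theorem it is corepresented by a connective module $\Sigma L_\eta$, and then $L_\eta$ corepresents $\Theta_\eta$. Finally, $L_\eta$ is almost perfect because $L_\eta\otimes_A\pi_0A$ is.
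\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We use Lurie's criterion \cite[Th.18.1.0.2]{SAG}. It states that a functor from rings to spaces is a spectral Deligne--Mumford stack if it is nilcomplete, is infinitesimally cohesive, has a cotangent complex, and agrees on discrete rings with a spectral Deligne--Mumford stack. The first three conditions hold for $\Mb_n$ by Lemma~\ref{cohesive} and Theorem~\ref{cotangent}. The last holds for $\Mb_1$ and for $\Mb_n[1/n]$ by (C1).

In general, let $\mathsf G\to\Mb_n$ be the open part of the universal group $G$ whose points generate the group of components of their geometric fibre. This map is representable, flat, surjective, and classically smooth. So $\mathsf G$ inherits the first three conditions. By (C2), the group $\mu_n$ acts freely on a generating component of the $n$-gon. The stabilisers of $\mathsf G$ on the cusp therefore embed in $C_2$, and those over the smooth locus are unramified. Thus $\mathsf G$ is classically Deligne--Mumford, and the criterion applies to it. Together with Lemma~\ref{formal}(3), this shows that $\Mb_n$ is a spectral algebraic stack.

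It is locally almost of finite presentation because it is classically of finite presentation and its cotangent complex is almost perfect. The completion was identified in Corollary~\ref{completion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(4)]
Let $V\subset\Mb_1$ be the open neighbourhood of the cusp where $j\neq0,1728$. Classically, $V$ is a $C_2$-gerbe over $\Z[j^{-1},(1-1728j^{-1})^{-1}]$, split by the curve
\[y^2+xy=x^3-\frac{36x+1}{j-1728}.\]
As \'etale covers lift uniquely, $V=[\widetilde V/C_2]$ for an affine spectral scheme $\widetilde V$.

Since $R$ is $I$-complete, $C_2$-torsors over $\Spec R$ and over $\Spf R$ are the same. Their rings of functions are $I$-complete, so their equivariant maps to $\widetilde V$ are also the same. Hence $V(R)\simeq V(\Spf R)$. A curve in $\Mb_1(R)$ that is degenerate over $\Spf R$ lies in $V(R)$, because $I$ is contained in the Jacobson radical. The space in question is therefore the space of framed curves over $\Spf R$. By Proposition~\ref{local} and Theorem~\ref{tate}(1), this is $\Map(\Spf R,\Spf\Sph\ps{q})$, with $\T$ as the universal curve.
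\end{proof}

\section{Orientations and topological modular forms}\label{s6}

We recall three results of Lurie. First, the orientations of a one-dimensional formal group $\widehat G$ over $A$ are corepresented by a nonconnective $A$-algebra $\mathfrak O(\widehat G)$, compatibly with base change. This algebra is weakly periodic and complex orientable, with Quillen formal group $\widehat G$ \cite[\S4.3]{EC2}. Second, $\mathfrak O(\hGm)=\KU$ over $\Sph$ \cite[Th.6.5.1]{EC2}. For the third, call $\widehat G$ \emph{balanced} if $\pi_0A\to\pi_0\mathfrak O(\widehat G)$ is an isomorphism and the odd homotopy groups of $\mathfrak O(\widehat G)$ vanish. Then the formal group of the universal elliptic curve is balanced on every affine \'etale chart of $\M$ \cite[Th.7.3.1]{EC2}.

\begin{prop}\label{balanced}
Let $A$ be a noetherian ring and let $\Spec A\to\Mb_n$ be flat. Then the formal group of the corresponding curve is balanced.
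\end{prop}

\begin{proof}
Being balanced is preserved by flat base change and is detected by faithfully flat base change. Form the cover (\ref{cover}) for $A$. Each $A[f_i^{-1}]$ is flat over $\M$, so Lurie's theorem applies to it.

The map $\Spf A'\to\Spf\Sph\ps{t}$ is a base change of $\Spec A\to\Mb_n$, so $A'\otimes_{\Sph[t]}\Sph$ is flat over $\Sph$. The noetherian ring $A'\otimes\Z$ is thus $t$-complete, and its reduction modulo $t$ is discrete and torsion-free. By Nakayama's lemma it is itself discrete and torsion-free, so $A'$ is flat over $\Sph$. As in Theorem~\ref{tate}(2), the framing identifies the formal group over $A'$ with $\hGm$. Its orientation classifier is therefore $A'\otimes\KU$, whose homotopy ring is $(\pi_0A')[u^{\pm1}]$ with $|u|=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Theorem~\ref{B}, the functor $\Mb_1$ is a spectral Deligne--Mumford stack with noetherian affine \'etale charts. The orientation classifiers on these charts form a quasi-coherent sheaf of nonconnective $\E_\infty$-algebras $\mathfrak O$. Its relative spectrum $\Mb_1^\ori$ represents oriented curves. By Proposition~\ref{balanced}, the underlying classical stack of $\Mb_1^\ori$ is $\Mb_\Ell$. On each affine chart, $\mathfrak O$ is even and weakly periodic, and the orientation identifies its classical Quillen formal group with the formal group of the curve. This identification is natural in the chart.

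In other words, $\mathfrak O$ defines natural elliptic cohomology theories on the affine \'etale site of $\Mb_\Ell$. By \cite[Th.A]{Dav}, every sheaf of $\E_\infty$-rings with this property is equivalent to $\OO^{\mathrm{top}}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Pull $\mathfrak O$ back along the map $\Spec\Sph\ps{q}\times BC_2\to\Mb_1$ of Theorem~\ref{tate}. By part 2 of that theorem, the result is $\KU\otimes\Sph\ps{q}=\KU\ps{q}$. The group $C_2$ acts through inversion on $\hGm$, that is, by complex conjugation. Taking global sections gives $\Tmf\to\KU\ps{q}^{hC_2}=\KO\ps{q}$. On modular forms, this map is evaluation on the classical Tate curve with its differential $dz/z$, which is the $q$-expansion.

For part 2, a $\Gamma(N)$-structure is an equivalence $(\Z/N)^2\simeq G[N]$ such that $G[N]$ meets every component of every geometric fibre. A $\Gamma_1(N)$-structure is a closed embedding $\Z/N\to G[N]$ whose image meets every such component. As $N$ is invertible, $G[N]$ is \'etale, so these structures depend only on the underlying classical curve. The two moduli problems are therefore \'etale over the union of the open substacks $\Mb_n[1/N]$ with $n\mid N$, and they extend those of \cite[IV]{DR}. Theorem~\ref{B} and Proposition~\ref{balanced} now apply exactly as in the previous proof.
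\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(5)]
By \cite[Th.A and Th.5.1]{DL}, the curve of Davies and Linskens is the unique oriented elliptic curve over $\KU\ls{q}$ with the following four properties. It lifts the classical Tate curve, its formal group is $\hGm$, the map $\TMF\to\KU\ls{q}$ is rationally the $q$-expansion, and its oriented $\PP$-divisible group is the base change of their group $\T_{\mathrm{KM}}$. We have checked the first three for $\T$.

By \cite[\S2--4]{DL}, the value of $\T_{\mathrm{KM}}$ on a finite abelian group $H$ is $\coprod_{a\in H}\Spec\KU[\Lambda_a^\vee]$. Here $\coprod_aB\Lambda_a$ is the homotopy quotient of the free loop space of $BH$ by rotation, and $\Lambda_a=(H\times\R)/\langle(-a,1)\rangle$. The loops $a$ give base points that are natural in $H$, and the space of pointed maps between two such classifying spaces is the set of homomorphisms. So the functoriality of $\T_{\mathrm{KM}}$ in $H$ is that of the character groups
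\[\Lambda_a^\vee=\{(\chi,s)\in\Hom(H,\Q/\Z)\times\Q:\chi(a)\equiv s\bmod\Z\}.\]
Take $n=1$ and $H=(\frac1N\Z/\Z)^r$, and let $v\in\frac1N\Z^r$ represent $a$. The map
\[\ell+c\mapsto(\ell|_H,\ \ell(v)+c)\]
identifies the group completion of $Q_{v,N}$ with $\Lambda_a^\vee$. It sends $t$ to $q=(0,1)$, is invariant under periods, and is natural in $r$ and $N$. Hence $\T_{\mathrm{KM}}$ is the base change of the $\PP$-divisible group in Theorem~\ref{tate}(3).

The orientation of $\T_{\mathrm{KM}}$ comes from that of $\mu_{\PP^\infty}$ over $\KU$, through the component $a=0$ of constant loops. The same is true of our orientation, because the component $v=0$ maps to $\mathfrak G=\Gm$ by the standard inclusion. This proves the fourth property.
\end{proof}

\end{document}
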